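\documentclass[leqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\q}[1]{\overline{#1}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\ld}{\mathsf{d}}
\let\le\leqslant
\let\ge\geqslant

\title{Minimal growth rates of groups are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

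\begin{abstract}
It is an open problem to describe the real numbers that occur as the minimal exponential growth rate of a finitely generated group. In several classes of groups, whole intervals are known to be missed. We prove that there is no such gap in general: the minimal growth rates of finitely presented groups are dense in the half-line, and so are those of finitely generated linear groups. The proof has two parts. We first construct large linear groups that have, up to automorphism, a finite non-zero number of generating sets below a prescribed growth rate. We then raise the minimal growth rate in arbitrarily small steps by lamplighter extensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. Throughout, a \emph{generating set} is finite, symmetric and contains the identity. The \emph{growth rate} of a generating set $U$ and the \emph{minimal growth rate} of $G$ are
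$$
\omega(U)=\lim_{n\to\infty}\frac1n\log|U^n|
\qquad\text{and}\qquad
\omega(G)=\inf_U\omega(U),
$$
where $U$ ranges over all generating sets of $G$. The number $\omega(G)$ is also known as the \emph{algebraic entropy} of $G$. The group has \emph{uniform exponential growth} if $\omega(G)>0$.

Much is known about when $\omega(G)$ is positive. It is positive for non-elementary hyperbolic groups \cite{Kou} and for subgroups of $\GL_d(\C)$ that are not virtually nilpotent \cite{EMO}. It vanishes for some groups of exponential growth \cite{Wil}, among them Thompson's group $V$ \cite{SS}, and it takes arbitrarily small positive values \cite{GH}. Far less is known about which positive values occur. The exact value has been found only in special cases. These include free groups \cite{dlH}, some free and amalgamated products of finite groups \cite{Man,BT1}, and some metabelian Baumslag--Solitar and lamplighter groups \cite{BT2}.

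The general results point towards gaps. No non-trivial free product has minimal growth rate strictly between $\log\sqrt2$ and $\log\frac{1+\sqrt5}2$ \cite{BT1}. For each $d$, the minimal growth rates of the subgroups of $\GL_d(\C)$ that are not virtually solvable stay away from $0$ \cite{Bre}. Those of the non-elementary subgroups of a given hyperbolic group form a well-ordered, hence nowhere dense, set \cite{FS}. To our knowledge, it has remained open whether some interval of positive numbers contains no minimal growth rate at all.

\subsection{Absence of gaps.}
We show that there is no such interval.

\begin{thm}\label{T:dense}
Let $0\le\alpha<\beta$. Each of the following classes contains a group $G$ with $\alpha<\omega(G)<\beta$:
\begin{enumerate}[label=(\roman*)]
\item finitely generated groups that are linear over $\C$;
\item finitely presented groups.
\end{enumerate}
\end{thm}

This follows from a statement about the extensions of a fixed group. We call a finitely generated group $B$ a \emph{virtual subdirect product of free groups} if it has a subgroup of finite index that embeds in a product $F_1\times\dots\times F_m$ of $m\ge1$ free groups, with non-abelian projection to every factor.

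\begin{thm}\label{T:main}
Let $B$ be a virtual subdirect product of free groups. Let $\xi>\omega(B)$ and $\varepsilon>0$. There is a finitely generated group $G$ that is linear over $\C$, maps onto $B$, and satisfies
$$\xi\le\omega(G)\le\xi+\varepsilon.$$
\end{thm}

A group that maps onto $B$ has minimal growth rate at least $\omega(B)$. Thus Theorem~\ref{T:main} says that the minimal growth rates of these groups have closure exactly $[\omega(B),\infty)$.

\begin{ex}
The free product $\operatorname{PSL}_2(\Z)=\Z/2*\Z/3$ has minimal growth rate $\log\sqrt2$ \cite{Man}. The minimal growth rates of the linear groups that map onto it are therefore dense in $[\log\sqrt2,\infty)$. In particular, they are dense in the gap of \cite{BT1}.
\end{ex}

\begin{rem}
The groups of Theorem~\ref{T:main} contain non-abelian free subgroups. By \cite{Bre}, the size of the matrices must tend to infinity as $\omega(G)$ tends to $0$.
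\end{rem}

\subsection{Growth rates of a single generating set.}
Earlier realisation results concern one chosen generating set. The set of numbers $\omega(U)$ is studied in \cite{GH}, and Erschler proved by small cancellation that it has the cardinality of the continuum \cite{Ers}. The growth rates of subgroups of a free group, measured in the metric of the ambient group, fill an interval \cite{LWY}. These results do not locate $\omega(G)$. For that, one needs a lower bound for every generating set of $G$ that nearly matches the upper bound given by one of them.

We obtain such matching bounds without computing any growth rate, and without identifying a nearly optimal generating set. The method gives density, but it does not realise a prescribed value exactly. We leave the following open.

\begin{quest}
Is every positive real number the minimal growth rate of a finitely generated group?
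\end{quest}

\subsection{Strategy of proof.}
We use a discrete intermediate value argument. Starting from a group $L$ with $\omega(L)\le\xi$, we form extensions
$$(M_1\oplus\dots\oplus M_k)\rtimes L,$$
where each $M_j$ is the permutation module of an action of $L$ on finitely many copies of $\Z$. Suppose that the current extension has a generating set $U$ with $\omega(U)\le\xi$. We choose the next action so that the image of $U$ in $L$ moves very slowly along the lines. Then the next extension has minimal growth rate at most $\xi+\varepsilon$ (Proposition~\ref{P:one}).

The slow actions come from Grigorchuk's recursion \cite{Gri}, with weights as in \cite{Bar}. The principle that a permutational wreath product grows slowly when few lamps can be reached is due to Bartholdi and Erschler \cite{BE}. It is also used in \cite{SS}.

The main point is to show that this process stops. If the number of lines is bounded independently of $j$, then the abelianisation forces every generating set to grow fast once $k$ is large (Proposition~\ref{P:many}). However, the number of lines needed at each step depends on $U$, which changes from step to step. We get around this by choosing $L$ so that it has only finitely many generating sets of growth rate at most $\xi$, up to automorphism (Proposition~\ref{P:finite}).

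The group $L$ is an extension of $B$ whose field of matrix entries has maximal transcendence degree. Its existence rests on an upper bound for $|U^n|$ in terms of $\omega(U)$ that holds for all generating sets of $B$ at once (Proposition~\ref{P:controlled}). Fujiwara and Sela used small cancellation separators to show that growth rates in a hyperbolic group converge to those of its limit groups \cite{FS}. Our bound is a version of their argument that works in several trees simultaneously. The transcendence degree plays the role that Louder's Krull dimension \cite{Lou} has in \cite{FS}.

\section{Growth rates}

We record some standard facts. By Fekete's lemma,
\begin{equation}\label{E:fekete}
\omega(U)=\inf_{n\ge1}\frac1n\log|U^n|.
\end{equation}
If $\q G$ is a quotient of $G$ and $\q U$ is the image of $U$, then $\omega(\q U)\le\omega(U)$. Hence $\omega(\q G)\le\omega(G)$.

\begin{lem}\label{L:cover}
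If $\omega(G)<\beta$, then there is a finitely presented group $G'$ that maps onto $G$ and satisfies $\omega(G)\le\omega(G')<\beta$.
\end{lem}

\begin{proof}
Choose a generating set $U$ and $n\ge1$ with $|U^n|<e^{\beta n}$. Let $G'$ be presented by the generators $U$ and all relations of length at most $2n$ that hold in $G$. The balls of radius $n$ in $G'$ and in $G$ have the same cardinality. Now apply \eqref{E:fekete} in $G'$.
\end{proof}

\begin{lem}\label{L:index}
Let $U$ be a generating set of $G$, let $H$ be a subgroup of index at most $q$, and let $V=U^{2q}\cap H$. For every $n\ge1$,
$$U^n\cap H\subset V^n\qquad\text{and}\qquad|U^n|\le q\,|U^{n+q}\cap H|.$$
In particular, $V$ is a generating set of $H$.
\end{lem}

\begin{proof}
The Schreier graph of $H$ is connected and has at most $q$ vertices. So the right cosets of $H$ have representatives in $U^{q-1}$, with $H$ represented by $1$. Let $u_1\cdots u_n\in H$ with $u_j\in U$, and let $t_j$ represent $Hu_1\cdots u_j$. Then $u_1\cdots u_n$ is the product of the elements $t_{j-1}u_jt_j^{-1}\in V$. For the second assertion, if $g\in U^n$ and $t$ represents $Hg$, then $gt^{-1}\in U^{n+q}\cap H$.
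\end{proof}

A group is \emph{large} if a subgroup of finite index maps onto a non-abelian free group. Every group that maps onto a large group is large. By \emph{linear} we mean linear over $\C$. Linearity passes to subgroups, to finite direct products and, by inducing representations, to overgroups of finite index. It follows that a virtual subdirect product of free groups is both large and linear.

\section{Growth in products of free groups}

Formula \eqref{E:fekete} bounds $|U^n|$ from below in terms of $\omega(U)$. In this section we prove a reverse inequality whose constants do not depend on $U$.

\begin{df}
Let $C\ge1$. A finitely generated group has \emph{$C$-controlled growth} if, for every generating set $U$ and every $n\ge1$,
$$|U^n|\le(Cn)^C\,e^{(n+C)\,\omega(U)}.$$
\end{df}

\begin{prop}\label{P:controlled}
Every virtual subdirect product of free groups has $C$-controlled growth for some $C$.
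\end{prop}

\subsection{Axes in a tree.}
Let $F$ be a free group, acting freely on its Cayley tree $T$. We view $T$ as a geodesic metric space. An element $g\ne1$ preserves exactly one line, its axis $A_g$, along which it translates by a length $\ell(g)>0$. For $x\in T$ we have
\begin{equation}\label{E:displacement}
d(x,gx)=\ell(g)+2d(x,A_g).
\end{equation}
If $A_g$ and $A_h$ are disjoint, then
\begin{equation}\label{E:product}
\ell(gh)=\ell(g)+\ell(h)+2d(A_g,A_h).
\end{equation}
The \emph{overlap} of a line $A$ with a segment $[x,y]$ is the length of their intersection, taken to be $0$ if the intersection is empty. It equals the distance between the projections of $x$ and $y$ to $A$.

The first assertion of the next lemma is the case of trees of a well-known fact about hyperbolic spaces, see \cite{Kou,AL,BF}.

\begin{lem}\label{L:tree}
Let $V$ be a generating set of a non-abelian subgroup of $F$. Let $u\in V^2$ have maximal translation length $\ell$, and let $A$ be its axis. There are $o\in T$ and $v\in V$ with the following properties.
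\begin{enumerate}[label=(\roman*)]
\item $d(o,go)\le\ell$ for all $g\in V$, and $d(o,A)\le\ell$.
\item $vA\ne A$.
\item For every $x\in T$ and $r\ge0$, at most $r+1$ translates of $A$ lie within distance $r\ell$ of $o$ and have overlap at least $2\ell$ with $[o,x]$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in V\setminus\{1\}$ we have $2\ell(g)=\ell(g^2)\le\ell$. By \eqref{E:product}, the axes of any two such elements are at distance at most $\ell/2$. Their closed $\ell/4$-neighbourhoods are thus finitely many subtrees that meet pairwise, so they share a point $o$. By \eqref{E:displacement}, $d(o,go)\le\ell$ for all $g\in V$. Moreover $\ell+2d(o,A)=d(o,uo)\le2\ell$. This gives (i).

A subgroup of $F$ that preserves a line is cyclic, which gives (ii).

Suppose that $gA$ and $hA$ share a segment $[y,z]$ of length $\ell$. For suitable signs, both $gu^{\pm1}g^{-1}$ and $hu^{\pm1}h^{-1}$ send $y$ to $z$. The action is free, so these elements are equal and $gA=hA$. Thus distinct translates of $A$ share no segment of length $\ell$.

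If a line $gA$ meets $[o,x]$, the intersection starts at distance $d(o,gA)$ from $o$. By the previous paragraph, for two distinct translates with overlap at least $2\ell$, these distances differ by more than $\ell$. This gives (iii).
\end{proof}

\subsection{Separators.}
We now multiply two elements with a short word in between. The word is chosen so that the first element can be recovered from the product, up to polynomially many possibilities.

\begin{proof}[Proof of Proposition~\ref{P:controlled}]
Let $B$ be the group. Let $H\le F_1\times\dots\times F_m$ be a subgroup of index $q$ in $B$ with non-abelian projections. Put
$$K=8m+1,\qquad D=m(4K+1),\qquad P(n)=\bigl(K(n+D+2)\bigr)^{2m}.$$
Let $U$ be a generating set of $B$, and let $V=U^{2q}\cap H$. By Lemma~\ref{L:index}, $V$ generates $H$. The group $H$ acts on the Cayley tree $T_i$ of each $F_i$. We apply Lemma~\ref{L:tree} to the projection of $V$ to $F_i$. This yields a length $\ell_i$, a line $A_i$, a point $o_i$, and two elements, which we lift to $u_i\in V^2$ and $v_i\in V$.

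For $\mathbf p=(p_1,p_1',\dots,p_m,p_m')\in\{1,\dots,K\}^{2m}$, define the \emph{separator}
$$s(\mathbf p)=\bigl(u_1^{p_1}v_1u_1^{p_1'}\bigr)\cdots\bigl(u_m^{p_m}v_mu_m^{p_m'}\bigr)\in V^D.$$
Let $s_i$ be the product of the first $i-1$ brackets, and let $s_i'=s_iu_i^{p_i}v_i$. Since $u_i$ preserves $A_i$ and $v_i$ does not, the lines $s_iA_i$ and $s_i'A_i$ are distinct.

Let $g,h\in H$. We call $\mathbf p$ \emph{good for $(g,h)$} if, for every $i$, both $gs_iA_i$ and $gs_i'A_i$ have overlap at least $2\ell_i$ with $[o_i,g\,s(\mathbf p)\,h\,o_i]$.

\smallskip
\emph{Claim 1. Every pair $(g,h)\in H\times H$ has a good $\mathbf p$.}

There are $2m$ conditions, one for each exponent. Consider one exponent $p\in\{p_i,p_i'\}$ and fix all the others. We can write $g\,s(\mathbf p)\,h=g'u_i^ph'$, where $g'$ and $h'$ do not depend on $p$ and the line in the corresponding condition is $g'A_i$. Let $y$ and $z$ be the projections of $g'^{-1}o_i$ and $h'o_i$ to $A_i$. The overlap in question equals $d(y,u_i^pz)$. As $u_i$ translates along $A_i$ by $\ell_i$, this is less than $2\ell_i$ for at most four integers $p$. Hence the proportion of $\mathbf p$ that are not good is at most $2m\cdot4/K<1$.

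\smallskip
\emph{Claim 2. Let $w\in H$ and $n\ge1$. There are at most $P(n)$ triples $(g,\mathbf p,h)$ such that $g\in V^n$, $h\in H$, $\mathbf p$ is good for $(g,h)$, and $w=g\,s(\mathbf p)\,h$.}

There are $K^{2m}$ choices for $\mathbf p$. Fix one of them. By Lemma~\ref{L:tree}(i), the lines $gs_iA_i$ and $gs_i'A_i$ lie within distance $(n+D+1)\ell_i$ of $o_i$. By Lemma~\ref{L:tree}(iii) with $x=wo_i$, there are at most $n+D+2$ possibilities for each of them. No non-trivial element of $F_i$ preserves both $s_iA_i$ and $s_i'A_i$. So the two lines $gs_iA_i$ and $gs_i'A_i$ determine the projection of $g$ to $F_i$. These projections determine $g$, and then $h$. This proves Claim~2.

\smallskip
Let $b(n)=|U^n\cap H|$. We have $U^n\cap H\subset V^n$ and $V^D\subset U^{2qD}$. The two claims therefore give
$$b(n)\,b(r)\le P(n)\,b(n+2qD+r)\qquad\text{for all }n\ge1,\ r\ge0.$$
By induction, $b\bigl(j(n+2qD)\bigr)\ge\bigl(b(n)/P(n)\bigr)^j$ for every $j\ge1$. Letting $j\to\infty$ yields
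$$b(n)\le P(n)\,e^{(n+2qD)\,\omega(U)}.$$
With Lemma~\ref{L:index} we obtain
$$|U^n|\le q\,P(n+q)\,e^{(n+q+2qD)\,\omega(U)}.$$
Since $q$, $D$ and the polynomial $P$ do not depend on $U$, the proposition follows.
\end{proof}

\section{Groups with few generating sets of small growth}

A group may have infinitely many inequivalent generating sets of growth rate at most $\xi$. We remove this accumulation by passing to an extension.

\begin{prop}\label{P:finite}
Let $B$ be a finitely generated linear group with $C$-controlled growth, and let $\xi>\omega(B)$. There is a finitely generated linear group $L$ that maps onto $B$ and has the following property. The generating sets $U$ of $L$ with $\omega(U)\le\xi$ form a finite, non-empty union of $\Aut(L)$-orbits.
\end{prop}

\begin{proof}
Say $B\le\GL_d(\C)$. Let $\mathcal L$ be the set of finitely generated subgroups $L\le\GL_d(\C)$ such that
\begin{enumerate}[label=(\alph*)]
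\item $L$ maps onto $B$,
\item $L$ has a generating set of growth rate at most $\xi$,
\item $L$ has $C$-controlled growth.
\end{enumerate}
Then $B\in\mathcal L$. Let $N=\lceil C^Ce^{(1+C)\xi}\rceil$. By (c) with $n=1$, every generating set as in (b) has at most $N$ elements.

For $L\in\mathcal L$, let $\tau(L)$ be the transcendence degree over $\Q$ of the field generated by the entries of the elements of $L$. The entries of any generating set generate this field, so $\tau(L)\le Nd^2$. We choose $L\in\mathcal L$ with $\tau(L)$ maximal.

Suppose that $L$ has generating sets $U_1,U_2,\dots$ in pairwise distinct $\Aut(L)$-orbits, with $\omega(U_i)\le\xi$ for all $i$. We shall construct $L'\in\mathcal L$ with $\tau(L')>\tau(L)$.

Let $\F_N$ be the free group of rank $N$. Let $S\subset\F_N$ consist of a basis, its inverses and $1$. Choose epimorphisms $\pi_i\colon\F_N\to L$ with $\pi_i(S)=U_i$. Two epimorphisms onto $L$ with the same kernel differ by an automorphism of $L$. Hence the kernels of the $\pi_i$ are pairwise distinct.

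Let $R$ be the coordinate ring over $\Q$ of $(\GL_d)^N$. Homomorphisms $\F_N\to\GL_d(\C)$ correspond to ring homomorphisms $R\to\C$. Let $\mathfrak p_i\subset R$ be the kernel of the one that corresponds to $\pi_i$. It is a prime ideal, and $R/\mathfrak p_i$ has transcendence degree $\tau(L)$. Each $w\in\F_N$ defines a matrix $X_w\in\GL_d(R)$, and
\begin{equation}\label{E:kernel}
w\in\ker\pi_i\iff\text{all entries of $X_w-1$ lie in $\mathfrak p_i$.}
\end{equation}
In particular the ideals $\mathfrak p_i$ are pairwise distinct.

The ring $R$ is countable. After passing to a subsequence, each element of $R$ lies either in all but finitely many $\mathfrak p_i$, or in only finitely many. The elements of the first kind form a prime ideal $\mathfrak p$. As $R$ is Noetherian, $\mathfrak p\subset\mathfrak p_i$ for all large $i$. Discarding finitely many terms, we may assume that $\mathfrak p\subsetneq\mathfrak p_i$ for all $i$.

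The domain $R/\mathfrak p$ is finitely generated over $\Q$, so it embeds in $\C$. This gives a homomorphism $\pi\colon\F_N\to\GL_d(\C)$, whose image we call $L'$. The equivalence \eqref{E:kernel} holds with $\pi$ and $\mathfrak p$ in place of $\pi_i$ and $\mathfrak p_i$. There are two consequences. First, every $\pi_i$ factors through $\pi$. Second, for every finite set $W\subset\F_N$,
\begin{equation}\label{E:local}
|\pi(W)|=|\pi_i(W)|\qquad\text{for all large }i.
\end{equation}

We check that $L'\in\mathcal L$. It maps onto $L$, which gives (a). By \eqref{E:local} and property (c) of $L$, for every $n$ and all large $i$,
$$|\pi(S)^n|=|U_i^n|\le(Cn)^Ce^{(n+C)\xi}.$$
Thus $\omega(\pi(S))\le\xi$, which gives (b).

For (c), let $U$ be any generating set of $L'$. Write $U=\pi(W)$ with $W$ finite. Then $\pi_i(W)$ is the image of $U$ under an epimorphism $L'\to L$. It is therefore a generating set of $L$ of growth rate at most $\omega(U)$. For every $n$ and all large $i$ we get
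$$|U^n|=|\pi_i(W)^n|\le(Cn)^Ce^{(n+C)\,\omega(U)}.$$
This gives (c).

Finally, $R/\mathfrak p_i$ is a proper quotient of the finitely generated domain $R/\mathfrak p$, so its transcendence degree is smaller. Hence $\tau(L')>\tau(L)$, contrary to the choice of $L$.
\end{proof}

\section{Slow homomorphisms}

\subsection{Grigorchuk's recursion.}
Let
$$\Omega=\{1,\la\}*\{1,\lb,\lc,\ld\}$$
be the free product of a group of order two and a Klein four-group. We give the letters the weights
$$|\la|=3,\qquad|\lb|=5,\qquad|\lc|=4,\qquad|\ld|=3.$$
For $g\in\Omega$, let $|g|$ be the total weight of its reduced word. The weights of $\lb,\lc,\ld$ satisfy the triangle inequality, so $|gh|\le|g|+|h|$.

Write $[m]=\{1,\dots,m\}$. We regard the wreath product $\Omega\wr S_m$ as the group of permutations of $[m]\times\Omega$ of the form
$$g(i,x)=(g\cdot i,\ g_ix),\qquad g_1,\dots,g_m\in\Omega.$$
Then $(gh)_i=g_{h\cdot i}h_i$. We put $\|g\|=\sum_i|g_i|$, so that $\|gh\|\le\|g\|+\|h\|$.

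\begin{df}
Let $G$ be a group and $\varphi\colon G\to\Omega\wr S_m$ a homomorphism. We call $m$ the \emph{degree} of $\varphi$.
\begin{enumerate}[label=(\roman*)]
\item We say that $\varphi$ is \emph{full} if $G$ acts transitively on $[m]$ and, for every $i$, the homomorphism $g\mapsto\varphi(g)_i$ maps the stabiliser of $i$ onto $\Omega$.
\item Let $U$ be a generating set of $G$ and let $\sigma>0$. We say that $\varphi$ is \emph{$\sigma$-slow for $U$} if there is a constant $c$ such that $\|\varphi(g)\|\le\sigma n+c$ for all $n$ and all $g\in U^n$.
\end{enumerate}
\end{df}

Following \cite{Gri}, we define a homomorphism $\psi\colon\Omega\to\Omega\wr S_2$. The element $\psi(\la)$ is the transposition, with trivial coordinates. The other letters fix both points of $[2]$ and have coordinates
$$\psi(\lb)=(\la,\lc),\qquad\psi(\lc)=(\la,\ld),\qquad\psi(\ld)=(1,\lb).$$

\begin{lem}[cf.\ \cite{Gri,Bar}]\label{L:contraction}
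The homomorphism $\psi$ is full, and $\|\psi(g)\|\le\frac78|g|+3$ for all $g\in\Omega$.
\end{lem}

\begin{proof}
The elements $\lb,\lc,\ld$ and their conjugates by $\la$ fix $[2]$ pointwise. Each of the four letters occurs in each coordinate of their images. So $\psi$ is full.

We have $\|\psi(\la)\|=0$, while $\psi(\lb),\psi(\lc),\psi(\ld)$ have norms $7,6,5$. Thus $\|\psi(x)\|\le\frac78(|x|+|\la|)$ for $x\in\{\lb,\lc,\ld\}$. In a reduced word, every such letter $x$, except possibly the last one, is followed by $\la$. Hence $\|\psi(g)\|\le\frac78(|g|+3)$.
\end{proof}

\begin{prop}\label{P:slow}
Let $G$ be a large group with a generating set $U$, and let $\sigma>0$. There is a full homomorphism $G\to\Omega\wr S_m$, for some $m$, that is $\sigma$-slow for $U$.
\end{prop}

\begin{proof}
Some subgroup $H\le G$ of finite index $m$ maps onto a free group of rank three. Hence there is an epimorphism $\theta\colon H\to\Omega$. Let $t_1,\dots,t_m$ represent the left cosets of $H$. Define $g\cdot i$ by $gt_iH=t_{g\cdot i}H$, and put
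$$\varphi(g)_i=\theta\bigl(t_{g\cdot i}^{-1}\,g\,t_i\bigr).$$
This is a full homomorphism of degree $m$. By subadditivity, it is $\sigma_0$-slow for some $\sigma_0>0$.

Now let $\varphi$ be any full homomorphism of degree $m$. Let $G$ act on $[m]\times([2]\times\Omega)$ by
$$g(i,y)=\bigl(g\cdot i,\ \psi(\varphi(g)_i)\,y\bigr).$$
This defines a homomorphism $\varphi'$ of degree $2m$. It is full because $\varphi$ and $\psi$ are. By Lemma~\ref{L:contraction},
$$\|\varphi'(g)\|\le\tfrac78\|\varphi(g)\|+3m.$$
So if $\varphi$ is $\sigma_0$-slow for $U$, then $\varphi'$ is $\frac78\sigma_0$-slow for $U$. It suffices to repeat this step finitely many times.
\end{proof}

\subsection{Products of free groups of small growth.}
The next statement is due to Grigorchuk and de la Harpe \cite{GH}. We include the short proof.

\begin{prop}\label{P:base}
For every $\xi>0$ there is a virtual subdirect product of free groups $B$ with $\omega(B)<\xi$.
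\end{prop}

\begin{proof}
The group $\Omega$ has a non-abelian free subgroup $F$ of finite index, so it is large. Fix a generating set $U$ of $\Omega$. Let $\varphi\colon\Omega\to\Omega\wr S_m$ be full and $\xi$-slow for $U$, and let $B=\varphi(\Omega)$. The subgroup $B\cap F^m$ has finite index in $B$. By fullness, each of its projections has finite index in $F$, and hence is non-abelian.

An element of $\Omega$ of weight $s$ has at most $s/3$ letters, so there are at most $5^{s/3}\le2^s$ of them. Thus at most $m!\,(r+1)^m2^r$ elements of $\Omega\wr S_m$ have norm at most $r$. Taking $r=\xi n+c$, we get $\omega(\varphi(U))\le\xi\log2<\xi$.
\end{proof}

\section{Lamplighter extensions}

Let $\Omega$ act on $\Z$ by the isometries
$$\la x=1-x,\qquad\lb x=\lc x=-x,\qquad\ld x=x.$$
Then $\la\lb$ is a translation by $1$, and each $g\in\Omega$ moves $0$ by at most $|g|$. A full homomorphism $\varphi\colon G\to\Omega\wr S_m$ gives a transitive action of $G$ on
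$$Y_\varphi=[m]\times\Z,\qquad g(i,x)=(g\cdot i,\ \varphi(g)_i\,x).$$
We call the sets $\{i\}\times\Z$ the \emph{lines} of $Y_\varphi$. Let $M_\varphi$ be the $G$-module of finitely supported functions $Y_\varphi\to\Z$, with basis $(\delta_y)_{y\in Y_\varphi}$.

\subsection{Adding one module.}
A slow module has little effect on the growth rate. It matters that $\sigma$ below depends on $\varepsilon$ alone.

\begin{prop}\label{P:one}
For every $\varepsilon>0$ there is $\sigma>0$ with the following property. Let $U$ be a generating set of a group $G$, and let $\varphi\colon G\to\Omega\wr S_m$ be full and $\sigma$-slow for $U$. Then $M_\varphi\rtimes G$ has a generating set $U'$ with
$$\omega(U')\le\omega(U)+\varepsilon.$$
\end{prop}

\begin{proof}
Let $Z=\sum_{x\in\Z}e^{-\varepsilon|x|/2}$, and choose $\sigma>0$ with $5\sigma\log Z\le\varepsilon/2$. Let $y=(1,0)$ and $U'=U\cup\{\pm\delta_y\}$. This is a generating set, since $G$ acts transitively on $Y_\varphi$.

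For $g\in G$, the set $g([m]\times\{0\})$ meets the $i$-th line in one point, which we denote by $(i,x_i(g))$. If $j=g^{-1}\cdot i$, then $x_i(g)=\varphi(g)_j\,0$ and $x_i(gh)=\varphi(g)_j\,x_j(h)$. As $\Omega$ acts by isometries,
\begin{equation}\label{E:lipschitz}
\sum_{i}|x_i(gh)-x_i(g)|=\sum_j|x_j(h)|\le\|\varphi(h)\|.
\end{equation}
By slowness, there is an integer $r\ge1$ such that $\|\varphi(h)\|\le2\sigma r$ for all $h\in U^r$.

Consider a word of length $n$ in $U'$. Let $g_0=1,g_1,\dots,g_n$ be the images in $G$ of its prefixes. The word represents an element $(f,g_n)$, where $g_n\in U^n$ and $f$ is a sum of at most $n$ terms of the form $\pm\delta_{g_jy}$. Put $\rho_i=\max_{0\le j\le n}|x_i(g_j)|$. Then $\|f\|_1\le n$, and $f$ is supported on
$$E=\bigcup_i\ \{i\}\times\{-\rho_i,\dots,\rho_i\}.$$
We cut the word into blocks of length $r$. By \eqref{E:lipschitz}, an incomplete block changes $x_i$ by at most $2\sigma r$. Hence
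$$\rho_i\le2\sigma r+\sum_{1\le k\le n/r}\bigl|x_i(g_{kr})-x_i(g_{(k-1)r})\bigr|.$$
Summing over $i$ and using \eqref{E:lipschitz} again gives $\sum_i\rho_i\le2\sigma rm+2\sigma n$. So $|E|\le5\sigma n$ as soon as $n$ is large in terms of $m$, $r$ and $\sigma$.

For such $n$ there are at most $(5\sigma n+1)^m$ possible sets $E$. For each of them, the number of functions $f\colon E\to\Z$ with $\|f\|_1\le n$ is at most
$$e^{\varepsilon n/2}\sum_{f\colon E\to\Z}e^{-\varepsilon\|f\|_1/2}=e^{\varepsilon n/2}Z^{|E|}\le e^{\varepsilon n}.$$
Therefore $|U'^{\,n}|\le(5\sigma n+1)^m\,e^{\varepsilon n}\,|U^n|$ for all large $n$.
\end{proof}

\subsection{Adding many modules.}
Let $L$ be a finitely generated group. For a finite list $\Phi=(\varphi_1,\dots,\varphi_k)$ of full homomorphisms defined on $L$, with repetitions allowed, we put
$$G_\Phi=(M_{\varphi_1}\oplus\dots\oplus M_{\varphi_k})\rtimes L.$$

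\begin{lem}\label{L:linear}
The group $G_\Phi$ is finitely generated. If $L$ is linear, then so is $G_\Phi$.
\end{lem}

\begin{proof}
Each $M_{\varphi_j}$ is a cyclic $L$-module, which gives the first assertion. Let $m_j$ be the degree of $\varphi_j$. The group $G_\Phi$ embeds in the direct product of $L$ and the groups $M_{\varphi_j}\rtimes(\Isom(\Z)\wr S_{m_j})$. The $j$-th of these contains $(\Z\wr\Z)^{m_j}$ with finite index. Finally, $\Z\wr\Z$ is linear: it is isomorphic to the group generated by the affine maps $z\mapsto z+1$ and $z\mapsto tz$ of $\C$, for any transcendental $t$.
\end{proof}

\begin{lem}\label{L:translation}
For every $m$ there is an integer $l\ge1$ with the following property. Let $V$ be a generating set of a group $L$, and let $\varphi$ be a full homomorphism on $L$ of degree at most $m$. Then some element of $V^l$ acts on every line of $Y_\varphi$ as a non-trivial translation.
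\end{lem}

\begin{proof}
Let $q=2^mm!$ and $l=2qm^2$. This is increasing in $m$, so we may assume that $\varphi$ has degree $m$. Let $H\le L$ consist of the elements that preserve each line and act on it by a translation. Its index is at most $q$. Let $\chi_i\colon H\to\Z$ be the homomorphism that records the translation on the $i$-th line.

By fullness, some $g\in L$ fixes $i$ and has $\varphi(g)_i=\la\lb$. A positive power of $g$ lies in $H$, so $\chi_i\ne0$. By Lemma~\ref{L:index}, there is $v_i\in V^{2q}\cap H$ with $\chi_i(v_i)\ne0$.

Consider the elements $v_1^{p_1}\cdots v_m^{p_m}\in V^l$ with $0\le p_j\le m$. When the other exponents are fixed, $\chi_i$ vanishes for at most one value of $p_i$. So the proportion of exponent vectors for which some $\chi_i$ vanishes is at most $m/(m+1)<1$.
\end{proof}

\begin{prop}\label{P:many}
For all $m,N\ge1$ and $\xi>0$ there is $k_0$ with the following property. Let $\Phi$ be a list of $k\ge k_0$ full homomorphisms on $L$, each of degree at most $m$. Let $U$ be a generating set of $G_\Phi$ whose image $\q U$ in $L$ has at most $N$ elements. Then $\omega(U)>\xi$.
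\end{prop}

\begin{proof}
Let $l$ be given by Lemma~\ref{L:translation}, and choose $k_0$ such that
$$k_0/N^l-N>e^{(l+2)\xi}.$$
The set $\q U^{\,l}$ has at most $N^l$ elements. So there are $t\in\q U^{\,l}$ and $k'\ge k/N^l$ members of the list on all of whose lines $t$ acts as a non-trivial translation. Let $M$ be the direct sum of the corresponding $k'$ modules, and let $G=M\rtimes L$. This is a quotient of $G_\Phi$. We replace $U$ by its image in $G$, which does not increase the growth rate.

Summing the values of a function in each of the $k'$ summands gives an $L$-invariant epimorphism $\eta\colon M\to\Z^{k'}$. It extends to $G$, with $\eta(L)=0$. Choose $U_0\subset U$ containing exactly one element above each element of $\q U$. Every $u\in U$ can be written as $(uu_0^{-1})u_0$ with $u_0\in U_0$ and $uu_0^{-1}\in U^2\cap M$. Thus $U_0$ and $U^2\cap M$ together generate $G$. As $|U_0|\le N$, there are
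$$f_1,\dots,f_r\in U^2\cap M,\qquad r\ge k'-N,$$
whose images under $\eta$ are linearly independent.

The element $t$ permutes the basis of $M$ with no finite orbit. So $M$ is a free module over the Laurent polynomial ring $\Z[t^{\pm1}]$. We claim that $f_1,\dots,f_r$ are linearly independent over this ring. Suppose that $\sum_iP_i(t)f_i=0$, where not all $P_i$ vanish. Since $M$ is torsion-free over $\Z[t^{\pm1}]$, we may divide by a power of $t-1$ and assume that some $P_i(1)\ne0$. Applying $\eta$ gives $\sum_iP_i(1)\eta(f_i)=0$, a contradiction.

Let $g\in U^l$ lift $t$. For $i_1,\dots,i_n\in\{1,\dots,r\}$ we have, in $G$,
$$(f_{i_1}g)(f_{i_2}g)\cdots(f_{i_n}g)=\bigl(f_{i_1}+tf_{i_2}+\dots+t^{n-1}f_{i_n}\bigr)\,g^n.$$
By the claim, these are $r^n$ distinct elements of $U^{(l+2)n}$. Hence $\omega(U)\ge\frac{\log r}{l+2}>\xi$.
\end{proof}

\section{Density of minimal growth rates}

\begin{proof}[Proof of Theorem~\ref{T:main}]
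The group $B$ is linear, and it has controlled growth by Proposition~\ref{P:controlled}. Let $L$ be given by Proposition~\ref{P:finite}. It maps onto $B$, so it is large. Let $U_1,\dots,U_s$ represent the $\Aut(L)$-orbits of generating sets of $L$ of growth rate at most $\xi$, and let $N=\max_i|U_i|$.

Let $\sigma$ be given by Proposition~\ref{P:one} for $\varepsilon$. By Proposition~\ref{P:slow}, for each $i$ there is a full homomorphism on $L$ that is $\sigma$-slow for $U_i$. Let $m$ be the largest of their $s$ degrees. Precomposing with automorphisms of $L$, we obtain the following.

\smallskip
\noindent$(*)$ \emph{If $V$ is a generating set of $L$ with $\omega(V)\le\xi$, then $|V|\le N$, and some full homomorphism of degree at most $m$ is $\sigma$-slow for $V$.}
\smallskip

Call a finite list $\Phi$ of full homomorphisms on $L$ \emph{admissible} if all its members have degree at most $m$, and $G_\Phi$ has a generating set of growth rate at most $\xi$. The empty list is admissible. The image in $L$ of such a generating set has growth rate at most $\xi$, so it has at most $N$ elements by $(*)$. By Proposition~\ref{P:many}, the lengths of admissible lists are bounded.

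Let $\Phi$ be an admissible list of maximal length. Let $U$ be a generating set of $G_\Phi$ with $\omega(U)\le\xi$, and let $\q U$ be its image in $L$. By $(*)$, there is a full homomorphism $\varphi$ of degree at most $m$ that is $\sigma$-slow for $\q U$. Its composition with $G_\Phi\to L$ is full and $\sigma$-slow for $U$. Let $\Phi'$ be the list $\Phi$ followed by $\varphi$, and put
$$G=G_{\Phi'}=M_\varphi\rtimes G_\Phi.$$
Proposition~\ref{P:one} gives $\omega(G)\le\xi+\varepsilon$. On the other hand, $\Phi'$ is longer than $\Phi$, so it is not admissible. Thus every generating set of $G$ has growth rate greater than $\xi$, and $\omega(G)\ge\xi$. The group $G$ maps onto $L$, hence onto $B$. It is finitely generated and linear by Lemma~\ref{L:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dense}]
Choose $\xi$ and $\varepsilon>0$ with $\alpha<\xi<\xi+\varepsilon<\beta$. By Proposition~\ref{P:base}, there is a virtual subdirect product of free groups $B$ with $\omega(B)<\xi$. Theorem~\ref{T:main} now gives a finitely generated linear group $G$ with $\alpha<\omega(G)<\beta$, which proves (i). Applying Lemma~\ref{L:cover} to $G$ proves (ii).
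\end{proof}

\begin{thebibliography}{EMO05}

\bibitem[AL06]{AL} G.~N. Arzhantseva and I.~G. Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. (2) \textbf{73} (2006).

\bibitem[Bar98]{Bar} L. Bartholdi, \emph{The growth of Grigorchuk's torsion group}, Internat. Math. Res. Notices (1998), no.~20.

\bibitem[BE12]{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. \textbf{189} (2012).

\bibitem[Bre08]{Bre} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem[BF21]{BF} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem[BT16]{BT1} M. Bucher and A. Talambutsa, \emph{Exponential growth rates of free and amalgamated products}, Israel J. Math. \textbf{212} (2016).

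\bibitem[BT17]{BT2} M. Bucher and A. Talambutsa, \emph{Minimal exponential growth rates of metabelian Baumslag--Solitar groups and lamplighter groups}, Groups Geom. Dyn. \textbf{11} (2017).

\bibitem[Ers01]{Ers} A. Erschler, \emph{Growth rates of small cancellation groups}, arXiv:math/0103178.

\bibitem[EMO05]{EMO} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. \textbf{160} (2005).

\bibitem[FS23]{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023).

\bibitem[Gri84]{Gri} R.~I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984).

\bibitem[GH01]{GH} R.~I. Grigorchuk and P. de la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, in: Essays on geometry and related topics, Monogr. Enseign. Math. \textbf{38} (2001).

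\bibitem[Har00]{dlH} P. de la Harpe, \emph{Topics in geometric group theory}, University of Chicago Press, 2000.

\bibitem[Kou98]{Kou} M. Koubi, \emph{Croissance uniforme dans les groupes hyperboliques}, Ann. Inst. Fourier \textbf{48} (1998).

\bibitem[Lou12]{Lou} L. Louder, \emph{Krull dimension for limit groups}, Geom. Topol. \textbf{16} (2012).

\bibitem[LWY25]{LWY} M. Louvaris, D.~T. Wise and G. Yehuda, \emph{Subgroups of a free group with every growth rate}, arXiv:2505.10650.

\bibitem[Man11]{Man} A. Mann, \emph{The growth of free products}, J. Algebra \textbf{326} (2011).

\bibitem[SS26]{SS} R. Sauer and E. Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem[Wil04]{Wil} J.~S. Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. \textbf{155} (2004).

\end{thebibliography}

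\end{document}
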